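\documentclass[a4paper]{article}
\usepackage{geometry}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsthm,amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\cl}{\mathbf{cl}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Yes}{\mathtt{yes}}
\newcommand{\No}{\mathtt{no}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ov}{\overline}
\newcommand{\gen}[1]{\langle #1\rangle}
\newcommand{\cqed}{\renewcommand{\qedsymbol}{$\lrcorner$}}

\begin{document}

\title{\bf\Large Cutwidth: closed sets and a single-exponential algorithm}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent A graph has cutwidth at most $k$ if its vertices can be placed on a line so that at most $k$ edges pass over any gap.
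For two decades, the best published dependence on $k$ for deciding this property has been $2^{O(k^2)}$.
We give a deterministic algorithm that computes the cutwidth $k$ of an $n$-vertex graph, together with an optimum ordering, in time $2^{O(k)}\cdot n^{O(1)}$.
In particular, graphs of logarithmic cutwidth can be laid out optimally in polynomial time.
The same bound holds for the cutwidth of hypergraphs of bounded rank and for the pathwidth of graphs of bounded degree.

The algorithm uses neither typical sequences nor an approximate decomposition.
It repeatedly concatenates partial orderings and discards most of the results.
Its analysis rests on a counting theorem for sets that are closed under local improvements, which we prove using percolation.
\end{abstract}

\section{Introduction}

The \emph{width} of a vertex ordering is the largest number of edges leaving one of its prefixes, and the \emph{cutwidth} of a graph is the least width of an ordering.
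The parameter arises in circuit layout and graph drawing; see the survey~\cite{DPS}.
Computing it is NP-hard, even on planar subcubic graphs~\cite{MS}, and its parameterized complexity is still actively studied~\cite{Jac}.

For the parameterization by the optimum width $k$, Thilikos, Serna, and Bodlaender~\cite{TSB1} gave an algorithm based on the typical sequences of Bodlaender and Kloks~\cite{BK}.
As noted in~\cite{GPRTW}, it runs in time $2^{O(k^2)}\cdot n$.
Giannopoulou, Pilipczuk, Raymond, Thilikos, and Wrochna~\cite{GPRTW}, whose paper is our starting point, bounded the sizes of obstructions for cutwidth and derived a simpler algorithm running in time $2^{O(k^2\log k)}\cdot n$.
Running times of the form $2^{O(k^2)}\cdot n^{O(1)}$ are also known for pathwidth~\cite{Fur} and treewidth~\cite{KL}.

Both cutwidth algorithms sweep over an approximate decomposition and record how the processed part can be interleaved with the rest.
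Such a record includes the relative order of the boundary vertices, which already gives $2^{\Omega(k\log k)}$ states.
A single-exponential bound therefore calls for a different kind of dynamic programming.

\subsection{Algorithmic results.}

Our main result is the following. Graphs may have parallel edges.

\begin{theorem}\label{thm:main}
There is a deterministic algorithm that, given an $n$-vertex graph and an integer $k$, finds in time $2^{O(k)}\cdot n^{O(1)}$ an ordering of width at most $k$, or reports that none exists.
For hypergraphs whose hyperedges have size at most $r$, the same can be done in time $2^{O(r^4k)}\cdot n^{O(1)}$.
\end{theorem}

Unlike in~\cite{TSB1,GPRTW}, the dependence on $n$ is not linear. On the other hand, the running time stays polynomial up to $k=O(\log n)$, rather than $k=O(\sqrt{\log n})$.

\begin{corollary}\label{cor:main}
Consider an $n$-vertex graph of maximum degree $\Delta$, treewidth $w$, and pathwidth $p$.
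Its cutwidth can be computed in time $n^{O(w\Delta)}$, and its pathwidth in time $2^{O(\Delta^4p)}\cdot n^{O(1)}$.
\end{corollary}

Polynomial time for cutwidth with $w$ and $\Delta$ fixed was established in~\cite{TSB2}, with an exponent that is quadratic in $w$.
The problem is W[1]-hard for the parameter $w+\Delta$~\cite{Jac}.

\subsection{Results on closed sets.}

Think of a vertex set $A$ as a prefix under construction.
A \emph{$\theta$-move} appends some vertices to $A$ so that the cut never grows by more than $\theta$ and ends no larger than it started.
A set is \emph{closed} if it has no such move, and every set has a least closed superset, its \emph{closure}.
The fact that suitable moves can be made greedily is the commitment principle of Tamaki~\cite{Tam1} and Nagamochi~\cite{Nag}, who used it to obtain $n^{O(k)}$-time algorithms.

Our main combinatorial result, Theorem~\ref{thm:count}, says that only $2^{O(k)}\cdot n$ connected sets have $O(k)$ outgoing edges and are closures of $O(k)$ vertices.
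This holds for every $\theta$, and even if only some moves are allowed.
The statement is in the spirit of the bound on important separators~\cite{Marx}, which corresponds to very large $\theta$.
We first count the closed subsets of a region that can be absorbed by moves from outside.
We then pass to the whole graph by adapting a chaining argument that Easo, Severo, and Tassion~\cite{EST} used to count minimal cutsets in infinite graphs.

To use the theorem, we consider a lexicographically optimal ordering, in analogy with thin position of knots~\cite{Gab}.
We split it recursively at its deepest valleys, and show that each resulting piece is described by one of the counted sets and $O(k)$ further bits.
The algorithm builds the pieces bottom-up, in the style of positive-instance driven dynamic programming~\cite{Tam2}.
Computing true closures is as hard as the original problem, so the algorithm uses only moves contained in the sequences that it has already built.
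This is why we need the counting theorem for restricted sets of moves.

\section{Preliminaries}

\paragraph{Graphs and hypergraphs.}
We fix a hypergraph with vertex set $V$, where $n=|V|\geq 2$, whose hyperedges have sizes between $2$ and $r$ and may be repeated.
Components can be ordered separately, so we assume that it is connected.
For $A\subseteq V$, let $\ov A=V\setminus A$, and let $f(A)$ be the number of hyperedges meeting both $A$ and $\ov A$.
The width of an ordering of $V$ is the maximum of $f$ over its prefixes.

Let $G$ be the multigraph obtained by replacing each hyperedge with a clique.
The words \emph{edge}, \emph{neighbor}, \emph{connected}, and \emph{component} refer to $G$ and its induced subgraphs.
Let $e(A,B)$ be the number of edges between disjoint sets $A$ and $B$, and let $\delta(A)=e(A,\ov A)$. Then
\[ f(A)\leq\delta(A)\leq\rho f(A),\qquad\text{where }\rho=\lfloor r^2/4\rfloor.\]
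For graphs, $f=\delta$ and $\rho=1$.
Let $\partial A$ be the set of vertices of $A$ with a neighbor in $\ov A$, and let $N(A)=\partial\ov A$.
Both sets have size at most $\delta(A)$.

\paragraph{Submodularity.}
The function $f$ is symmetric and submodular, and it vanishes only on $\emptyset$ and $V$.
For $X\subseteq Y$, its minimizers on $[X,Y]=\{Z\colon X\subseteq Z\subseteq Y\}$ are closed under unions and intersections, so there is a largest and a smallest one.
For disjoint $A$ and $Z$, put $f(Z\mid A)=f(A\cup Z)-f(A)$. We have $|f(Z\mid A)|\leq f(Z)$.
For pairwise disjoint $A,B,Z$, considering one hyperedge at a time gives
\begin{equation}\label{eq:local}
0\leq f(Z\mid A)-f(Z\mid A\cup B)\leq 2e(Z,B).
\end{equation}
The middle expression is symmetric in $Z$ and $B$, and it is nondecreasing in each of them.
By~\eqref{eq:local}, the value $f(Z\mid A)$ depends on $A$ only through $A\cap N(Z)$. We call this \emph{locality}.

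\paragraph{Sequences.}
All sequences consist of distinct vertices. We identify a prefix with its vertex set, write $\pi|_Z$ for the subsequence of $\pi$ induced by $Z$, and write $\circ$ for concatenation.
To break ties, fix a bijection $\eps\colon V\to\{\frac1{n+1},\ldots,\frac n{n+1}\}$.
Let $\pi$ be a sequence disjoint from $A$, and let $P$ be the set of vertices preceding $v$ in $\pi$.
The \emph{height of $v$ over $A$} is
\[\max\{f(P\mid A),\,f(P\cup\{v\}\mid A)\}+\eps(v).\]

\section{Moves and closed sets}

\begin{definition}
A \emph{descent} from $A$ is a nonempty set $H\subseteq\ov A$ with $f(H\mid A)\leq0$.
For a real $\theta$, a \emph{$\theta$-move} from $A$ is an ordering of a descent $H$ in which all heights over $A$ are at most $\theta$.
Let $q$ be its last vertex. The move is
\begin{itemize}
\item \emph{strict} if $f(H\mid A)<0$;
\item \emph{minimal} if no proper subsequence is a $\theta$-move from $A$;
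\item \emph{tight} if $f(Z\mid A)\geq f(H\mid A)$ for all $Z\subseteq H$, and $f(Z\mid A)\geq 0$ for all $Z\subseteq H\setminus\{q\}$.
\end{itemize}
\end{definition}

\begin{lemma}\label{lem:moves}
Let $\pi$ be a $\theta$-move from $A$ with vertex set $H$ and last vertex $q$.
\begin{enumerate}
\item[(i)] If $P$ is a prefix of $\pi$ and $Z\neq\emptyset$ minimizes $f(\cdot\mid A)$ over the subsets of $P$, then $\pi|_Z$ is a $\theta$-move from $A$.
\item[(ii)] If $\pi$ is minimal, then $f(Z\mid A)>f(H\mid A)$ for $\emptyset\neq Z\subsetneq H$, and $f(Z\mid A)>0$ for $\emptyset\neq Z\subseteq H\setminus\{q\}$. In particular, $\pi$ is tight.
\item[(iii)] If $\pi$ is tight, $A\subseteq B$, and $H\not\subseteq B$, then $\pi|_{H\setminus B}$ is a $\theta$-move from $B$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (i), we have $f(Z\mid A)\leq 0$, and submodularity gives $f(C\cap Z\mid A)\leq f(C\mid A)$ for every prefix $C\subseteq P$.
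For (ii), apply (i) with $P=H$ and with $P=H\setminus\{q\}$, noting that a set containing a descent contains a nonempty minimizer.

For (iii), every prefix $P$ satisfies $f(P\setminus B\mid B)\leq f(P\mid A)-f(P\cap B\mid A)$.
The right side is at most $f(P\mid A)$ if $P\neq H$, and it is at most $0\leq f(H\setminus\{q\}\mid A)$ if $P=H$.
Hence $H\setminus B$ is a descent from $B$ and no height increases.
\end{proof}

A \emph{repertoire} is a set $\M$ of sequences that is closed under reversal and under taking subsequences.
Given $\M$ and $\theta$, a set $A$ is \emph{closed} if no member of $\M$ is a $\theta$-move from $A$.
Until the end of Section~\ref{sec:count}, we fix $\M$ and $\theta$, and \emph{move} means a $\theta$-move belonging to $\M$.

\begin{lemma}\label{lem:closure}
The following statements hold.
\begin{enumerate}
\item[(i)] A closed superset of $A$ contains all vertices of every tight move from $A$.
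\item[(ii)] Intersections of closed sets are closed. The least closed superset $\cl(A)$ of $A$ is obtained by adding minimal moves for as long as possible. In particular, $f(\cl(A))\leq f(A)$.
\item[(iii)] If $\emptyset$ is not closed, then $V$ is the only closed set. Otherwise, every union of components of a closed set is closed. In both cases, closures of connected sets are connected.
\end{enumerate}
\end{lemma}

\begin{proof}
Statement (i) follows from Lemma~\ref{lem:moves}(iii). It implies (ii), as every move contains a minimal one.
For (iii), the only descent from $\emptyset$ is $V$, so the first assertion follows from (i).
Let $A'$ be a union of components of a closed set $A$. A minimal move from $A'$ lies in $A\setminus A'$, so by locality it is a move from $\emptyset$. This gives the second assertion, and the third follows.
\end{proof}

\section{The number of closed sets}\label{sec:count}

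This section proves the following theorem. The bound does not depend on $\M$ or $\theta$.

\begin{theorem}\label{thm:count}
For every integer $K\geq1$, there are at most $2^{O(\rho K)}\cdot n$ connected sets $U$ such that $\delta(U)\leq K$ and $U=\cl(T)$ for some $T$ with $1\leq|T|\leq K$.
\end{theorem}

\subsection{A local bound}

\begin{lemma}\label{lem:local}
Let $W\subsetneq V$ satisfy $\cl(\ov W)=V$, let $u\in W$, and let $j\geq1$.
There are at most $2^{60j}$ connected closed sets $A$ with $u\in A\subseteq W$ and $\delta(A)\leq j$.
\end{lemma}

\begin{proof}
Let $\mathcal A$ be the family of these sets.
We decompose $W$ into a hierarchy of blocks, independently of $\mathcal A$, and then identify each member of $\mathcal A$ by $O(j)$ positive and negative tokens.

\medskip\noindent{\bf Blocks.}
The blocks are the nodes of an ordered rooted forest. The \emph{level} of a block is the number of its proper ancestors.
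A block carries a nonempty set $D\subseteq W$, an ordering $\pi_D\in\M$ of $D$ with first vertex $p(D)$, a set $L$ disjoint from $D$, and a function $b\colon D\to\mathbb Z$.
We refer to it as $D$, although distinct blocks may carry the same set.
For $Z\subseteq D$, put $b(Z)=\sum_{v\in Z}b(v)$ and $\gamma(Z)=f(Z\mid L)-b(Z)$. The function $\gamma$ is submodular.
A block of level $i$ will satisfy:
\begin{itemize}
\item[(B1)] $\gamma(D)=0$, and $\gamma(Z)\geq1$ for $\emptyset\neq Z\subsetneq D$.
\item[(B2)] $\max\{\gamma(P),\gamma(P\cup\{v\})\}+\eps(v)\leq\theta-i$ for consecutive prefixes $P$ and $P\cup\{v\}$ of $\pi_D$.
\item[(B3)] If $b(v)>0$, then $v=p(D)$ and $v$ is also the first vertex of a proper ancestor of $D$.
\end{itemize}

The roots come from a succession of minimal moves leading from $\ov W$ to $V$.
If such a move $\pi_D$ starts from $L$ and has last vertex $q$, put $b(q)=f(D\mid L)\leq0$ and let $b$ vanish elsewhere.
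Lemma~\ref{lem:moves}(ii) gives the three properties.

Blocks with $|D|=1$ are leaves. Otherwise, let $p$ and $q$ be the first and last vertices of $\pi_D$.
Obtain $b'$ from $b$ by adding $1$ at $p$ and subtracting $1$ at $q$, and put $\gamma'(Z)=f(Z\mid L)-b'(Z)$.
By (B1), $\gamma'$ is nonnegative and $\gamma'(D)=0$.
Take a maximal chain $\emptyset=Z_0\subsetneq\cdots\subsetneq Z_m=D$ of zeros of $\gamma'$.
The $t$-th child of $D$ has vertex set $Z_t\setminus Z_{t-1}$, the restrictions of $\pi_D$ and $b'$, and $L\cup Z_{t-1}$ in place of $L$.
Its function is $Z\mapsto\gamma'(Z_{t-1}\cup Z)$, so (B1) follows from maximality.
By submodularity, $\gamma'(Z_{t-1}\cup(P\cap Z_t))\leq\gamma'(P)$ for every prefix $P$.
Moreover, $\gamma'(P)=\gamma(P)-1$ for nonempty proper prefixes, so passing from $\gamma$ to $\gamma'$ lowers each maximum in (B2) by one. This gives (B2).
Property (B3) holds because a first vertex remains first in every subsequence that contains it.
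By (B2), the forest is finite.

We note that (B1) implies, for every block $D$ and every $Z\subseteq D$,
\begin{equation}\label{eq:b}
b(Z)\geq f(Z\mid L\cup(D\setminus Z))\geq -f(Z).
\end{equation}

\medskip\noindent{\bf Negative tokens.}
Fix $A\in\mathcal A$. A block is \emph{bad} for $A$ if it contains a descent $H$ from $A$, and it is \emph{critical} if $H$ can be chosen with $b(v)\leq0$ for all $v\in H$.
A leaf $\{v\}$ is not bad, since $\eps(v)\leq\theta$ by (B2) and $A$ is closed.

\begin{claim}\label{cl:critical}
At most $4j$ blocks are critical for $A$.
\end{claim}
\begin{proof}
Let $H$ witness that a block $D$ of level $i$ is critical. Let $P$ be a prefix of $\pi_D$ and $Z=P\cap H$.
Since $b(Z)\leq0$ and $\gamma$ is nonnegative and submodular, $f(Z\mid L)\leq\gamma(Z)\leq\gamma(P)+\gamma(H)$.
Using the monotonicity in~\eqref{eq:local} and then~\eqref{eq:b}, we get
\begin{align*}
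f(Z\mid A)\leq f(Z)&\leq f(Z\mid L)+f(H)-f(H\mid L)\\
&\leq\gamma(P)+f(H)-b(H)\leq\gamma(P)+2f(H).
\end{align*}
Thus all heights of $\pi_D|_H$ over $A$ are at most $\theta-i+2f(H)$. As $A$ is closed, $2f(H)\geq i+1$.
On the other hand, $f(H)\leq f(H\mid A)+2e(H,A)\leq2e(H,A)$.
Hence $i+1\leq4e(A,D\setminus A)$.

Sum this inequality over the critical blocks with no critical proper descendant.
These blocks are pairwise disjoint, so they and their ancestors number at most $4\delta(A)$.
\cqed\end{proof}

A \emph{token} is an edge, a vertex, or a block.
Let $\No(A)$ consist of the edges leaving $A$, the critical blocks, and those first vertices of critical blocks that lie outside $A$.
Then $|\No(A)|\leq9j$.

\begin{claim}\label{cl:no}
If a block $D$ contains a descent $H$ from $A$, then $D\in\No(A)$ or $p(D)\in H\cap\No(A)$.
\end{claim}
\begin{proof}
If $D$ is not critical, then $p(D)\in H$ by (B3), so $p(D)\notin A$.
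The topmost ancestor of $D$ with first vertex $p(D)$ contains $H$, and by (B3) its function $b$ is nowhere positive. So this ancestor is critical.
\cqed\end{proof}

\noindent{\bf Cells and fragments.}
A \emph{cell} is a block that is not bad for $A$, while all its proper ancestors are.
The cells partition $W$ and are linearly ordered by the forest. The set $L$ of a cell is the union of $\ov W$ and all earlier cells.
Combine the functions of the cells into one function $b\colon W\to\mathbb Z$, and put $\|Z\|=\sum_{v\in Z}|b(v)|$.

A bad block whose first vertex lies in $A$ is critical, by (B3).
Each unit added to $b$ at a vertex of $A$ comes from a different such block, so the positive values of $b$ on $A$ sum to at most $4j$.
By~\eqref{eq:b} and submodularity, every cell satisfies $b(A\cap D)\geq f(A\cap D\mid L\cup\ov A)$.
These bounds telescope to $b(A)\geq f(V)-f(\ov A)\geq-j$. Therefore
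\begin{equation}\label{eq:norm}
\|A\|\leq9j.
\end{equation}

A \emph{fragment} is a component of $A\cap D$ for a cell $D$.

\begin{claim}\label{cl:order}
The fragments can be listed as $F_1,\ldots,F_m$ with $u\in F_1$ so that the following holds, where $B_t=F_1\cup\cdots\cup F_{t-1}$.
For $t\geq2$, the set $N(F_t)\cap B_t$ is nonempty, and it lies either entirely in cells before that of $F_t$, or entirely in cells after it.
\end{claim}
\begin{proof}
Adjacent fragments lie in different cells. Directing each adjacency towards the later cell gives a weakly connected acyclic digraph.
We keep the set of listed fragments \emph{convex}, meaning that no directed path leaves it and later returns.
If the set has an out-neighbor, list one, say $F$, in the earliest possible cell.
By convexity, there is no directed path from $F$ to the set. By the choice of $F$, no path from the set to $F$ has an unlisted internal node.
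So $F$ is as required, and convexity is preserved.
If there is no out-neighbor, list an in-neighbor in the latest possible cell and argue symmetrically.
\cqed\end{proof}

Put $g_t(Z)=f(Z\mid B_t)$ for $Z\subseteq F_t$, and let $D$ be the cell of $F_t$.
In the two cases of Claim~\ref{cl:order}, locality and submodularity give, respectively,
\begin{equation}\label{eq:two}
g_t(Z)\geq f(Z\mid L)=\gamma(Z)+b(Z),\qquad
g_t(Z)\geq f(Z\mid\ov{L\cup D})=\gamma(D\setminus Z)-b(Z).
\end{equation}
The last equality uses the symmetry of $f$. In either case $g_t(Z)\geq-\|F_t\|$, and this also holds for $t=1$.
So the integers $c_t=g_t(F_t)+\|F_t\|$ are nonnegative, and
\[\sum_t c_t=f(A)+\|A\|\leq10j.\]

Call $F_t$ \emph{free} if it is a whole cell $D$ and $\|F_t\|=c_t=0$.
In that case, the difference between the two sides of the applicable inequality in~\eqref{eq:two} is nondecreasing in $Z$ and vanishes at $\emptyset$ and at $D$.
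So equality holds throughout. By (B1) and (B2), either $\pi_D$ or its reversal is then a tight move from $B_t$.
Note that $F_1$ is not free, as $f(F_1)>0$.

Cells are connected, by (B1) and locality. Hence a fragment that is not a whole cell is incident with an edge leaving $A$.
It follows that at most $j+9j+10j=20j$ fragments are not free.

\medskip\noindent{\bf Positive tokens.}
For each non-free fragment $F_t$, we define a chain $Z_0\subsetneq Z_1\subsetneq\cdots\subsetneq Z_\ell=F_t$.
Let $R_0=\{u\}$ if $t=1$, and $R_0=\emptyset$ otherwise.
Given $R_i$, let $Z_i$ be the largest minimizer of $g_t$ on $[R_i,F_t]$.
If $Z_i\neq F_t$, choose an edge from $B_t\cup Z_i$ to some $w\in F_t\setminus Z_i$, and put $R_{i+1}=Z_i\cup\{w\}$.
Such an edge exists because $F_t$ is connected and, for $t\geq2$, adjacent to $B_t$.
The values $g_t(Z_i)$ strictly increase, so $\ell\leq c_t$.

Let $\Yes(A)$ consist of all the chosen edges, the cells containing non-free fragments, and those first vertices of such cells that lie in $A$.
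Then $|\Yes(A)|\leq50j$ and $\Yes(A)\cap\No(A)=\emptyset$.

\begin{claim}\label{cl:pairs}
If $A,A'\in\mathcal A$ and $\Yes(A)\cap\No(A')=\emptyset$, then $A\subseteq A'$.
\end{claim}
\begin{proof}
We use the fragments of $A$, and show that $B_t\subseteq A'$ implies $F_t\subseteq A'$.
If $F_t$ is free, this is Lemma~\ref{lem:closure}(i).
Otherwise, let $D$ be its cell and follow its chain, starting from $R_0\subseteq A'$.
Suppose that $R_i\subseteq A'$. By submodularity and the choice of $Z_i$,
\[f(Z_i\setminus A'\mid A')\leq g_t(Z_i)-g_t(Z_i\cap A')\leq0.\]
If $Z_i\setminus A'$ were nonempty, it would be a descent from $A'$ contained in $D\cap A$.
Claim~\ref{cl:no}, applied to $A'$, would then put $D$ or $p(D)$ in $\Yes(A)\cap\No(A')$.
Hence $Z_i\subseteq A'$. If $i<\ell$, the next chosen edge does not leave $A'$, so $R_{i+1}\subseteq A'$.
\cqed\end{proof}

We finish with the standard set-pair argument. Let $Q$ be a uniformly random set of tokens.
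For $A\in\mathcal A$, the event that $Q$ contains $\Yes(A)$ and avoids $\No(A)$ has probability at least $2^{-59j}$.
By Claim~\ref{cl:pairs}, these events are pairwise disjoint.
\end{proof}

\subsection{From the local bound to the global one}

We use the Harris inequality~\cite{Har}: under a product measure, the probability that several increasing events all occur is at least the product of their probabilities.
The sequence $x_1,x_2,\ldots$ in the proof below follows an idea of~\cite{EST}.
In our setting reachability is not symmetric, and Claim~\ref{cl:return} makes up for this.

\begin{proof}[Proof of Theorem~\ref{thm:count}]
By Lemma~\ref{lem:closure}(iii), we may assume that $\emptyset$ is closed.
Mark each edge of $G$ independently with probability $\lambda=2^{-186\rho}$.
Call a set \emph{sealed} if it is closed and all edges leaving it are marked.
Intersections of sealed sets are sealed, so every set $Z$ has a least sealed superset $\gen Z$.
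Each event $w\in\gen Z$ is increasing in the set of unmarked edges.

Let $U=\cl(T)$ be as in the statement, and let $v\in T$. We prove that
\begin{equation}\label{eq:goal}
\Pr[\gen v=U]\geq\lambda^K2^{-18K}.
\end{equation}
This suffices, because for a fixed $v$ these events are disjoint.

Add $\partial U$ to $T$, so that $|T|\leq2K$, and put $W=U\setminus T$. Then $W\neq V$ and $\cl(\ov W)=V$.
With probability at least $\lambda^K$, all edges leaving $U$ are marked, and from now on we condition on this event.
Thus $U$ is sealed. The edges inside $U$, which include all edges incident with $W$, are still marked independently.

\begin{claim}\label{cl:return}
For every $u\in U$, we have $\Pr\big[u\notin\gen{T\cap\gen u}\big]\leq1/4$.
\end{claim}
\begin{proof}
We may assume that $u\in W$. Call a set \emph{$W$-closed} if it is closed for the repertoire of those members of $\M$ that lie in $W$.
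Closed sets are $W$-closed, and Lemma~\ref{lem:local} applies to $W$ and this smaller repertoire.

Put $A_2=\gen u$ and $A_1=\gen{T\cap A_2}$, so that $A_1\subseteq A_2\subseteq U$.
By Lemma~\ref{lem:closure}(iii), the components of $A_1$ that meet $T$ form a sealed set. Hence every component of $A_1$ meets $T$.
Suppose that $u\notin A_1$, and let $A$ be the component of $A_2\setminus A_1$ containing $u$.
Then $A\subseteq W$, and all edges leaving $A$ are marked.
We bound the number of sets $A$ with $\delta(A)=j$ that arise in this way for some marking.

Let $A^+$ be the least $W$-closed superset of $A$.
It is connected, it lies in $W\cap A_2$, and $\delta(A^+)\leq\rho f(A)\leq\rho j$.
By Lemma~\ref{lem:local}, there are at most $2^{60\rho j}$ possibilities for it.

Put $R=A^+\setminus A$. Every neighbor of $A$ in $R$ belongs to $A_1$.
A minimal move from $R$ within $W$ must lie in $A^+$, and hence in $A$. By locality, it would also be a move from the $W$-closed set $A^+\cap A_1$.
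So $R$ is $W$-closed, and so are its components.

Each component of $R$ contains a neighbor of $A$. This neighbor is joined to $T$ by a path in $A_1$, which avoids $A$ and eventually leaves $A^+$.
Hence each component of $R$ meets $\partial A^+$.
We have $|\partial A^+|\leq\rho j$, and the values of $\delta$ on the components sum to $\delta(R)\leq2\rho j$.
So there are at most $2^{3\rho j}$ ways to specify, for all components, a vertex in $\partial A^+$ and the value of $\delta$.
Given these, Lemma~\ref{lem:local} leaves at most $2^{120\rho j}$ possibilities for $R$.

Altogether there are at most $2^{183\rho j}$ possibilities for $A$.
The probability in question is therefore at most $\sum_{j\geq1}2^{183\rho j}\lambda^j\leq1/7$.
\cqed\end{proof}

We choose vertices $x_1=v,x_2,\ldots$ of $U$ deterministically, and write $Z_i$ for the random set $\gen{\{x_1,\ldots,x_i\}}$.
Suppose that some $w\in U$ has $\Pr[w\in Z_i]<1/2$.
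Since $U$ is connected, we can choose such a $w$ with a neighbor $w'\in U$ satisfying $\Pr[w'\in Z_i]\geq1/2$.
Then $\Pr[w\in Z_i]\geq1/2-\lambda\geq1/4$. Put $x_{i+1}=w$.

By Claim~\ref{cl:return}, with probability at least $1/4$ we have both $w\notin Z_i$ and $w\in\gen{T\cap\gen w}$.
In that case, some vertex of $T\cap\gen w$ lies in $Z_{i+1}\setminus Z_i$.
So the expectation of $|T\cap Z_i|$ grows by at least $1/4$ in each step, and the process stops at some $x_m$ with $m\leq4|T|$.
At that point, each vertex of $T$ lies in $Z_m$ with probability at least $1/2$.

By the Harris inequality, with probability at least $4^{-m}2^{-|T|}\geq2^{-18K}$ we have $x_{i+1}\in Z_i$ for all $i<m$, and $T\subseteq Z_m$.
Then $\gen v=Z_m\supseteq\cl(T)=U$. As $U$ is sealed, this proves~\eqref{eq:goal}.
\end{proof}

\section{The canonical ordering and its pieces}

Consider a sequence placed after a set $A$. The \emph{key} of its $i$-th vertex is the pair $(h,-i)$, where $h$ is the height of that vertex over $A$.
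Keys are compared lexicographically.
Among orderings of a fixed set, one is \emph{better over $A$} than another if its decreasingly sorted list of keys is lexicographically smaller.
Equivalently, the largest key that occurs in just one of the two belongs to the other ordering.
This is a linear order, since a key determines a vertex and its position.

Let $\sigma=(v_1,\ldots,v_n)$ be the best ordering of $V$ over $\emptyset$.
It has optimum width, because the width of an ordering is the integer part of its largest height.
Put $C_i=\{v_1,\ldots,v_i\}$ and $f_i=f(C_i)$, let $h_i$ be the height of $v_i$, and write $\sigma(x,y]=(v_{x+1},\ldots,v_y)$.

\begin{observation}\label{obs:best}
The following statements hold.
\begin{enumerate}
\item[(i)] For $x<y$, the sequence $\sigma(x,y]$ is the best ordering of $S=C_y\setminus C_x$ over $C_x\cap N(S)$.
\item[(ii)] Let $\sigma'$ be an ordering of $V$ in which every vertex has height at most $\eta$, or has a key no larger than in $\sigma$. Then every $v_i$ with $h_i>\eta$ has the same key in $\sigma'$ as in $\sigma$.
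\end{enumerate}
\end{observation}

Indeed, reordering $S$ changes no keys outside $S$. By locality, the keys inside $S$ differ from those over $C_x\cap N(S)$ by a common shift. This gives (i).
If (ii) failed, the largest key of $\sigma$ that changes would exceed all the new keys, and $\sigma'$ would be better than $\sigma$.

The next lemma is a form of linkedness. Its proof is the uncrossing argument used in~\cite{GPRTW}, which goes back to~\cite{GGW}.

\begin{lemma}\label{lem:linked}
For $x\leq y$, the largest minimizer $Z$ of $f$ on $[C_x,C_y]$ is a prefix of $\sigma$.
\end{lemma}

\begin{proof}
Let $\sigma'=\sigma|_Z\circ\sigma|_{\ov Z}$.
For $C\in[C_x,C_y]$, submodularity gives $f(C\cup Z)\leq f(C)$ and $f(C\cap Z)\leq f(C)$, and the latter is strict unless $C\subseteq Z$.
So no height increases.
A vertex that moves earlier lies in $Z$ and is preceded in $\sigma$ by a vertex outside $Z$, so its height strictly decreases.
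Hence no key increases, and $\sigma'=\sigma$ by Observation~\ref{obs:best}(ii) with $\eta=0$.
\end{proof}

We view $0,\ldots,n$ as \emph{positions}, where $i-1$ and $i$ are joined by \emph{step $i$}, of height $h_i$.
Write $i\prec j$ if $f_i<f_j$, or if $f_i=f_j$ and $i>j$.
Let $I(i,\eta)$ be the maximal interval of positions that contains $i$ and has no step higher than $\eta$.
The \emph{depth} $d(i)$ is the least $\theta$ for which $I(i,f_i+\theta)$ contains a position $j\prec i$, with $d(n)=\infty$.
Thus $d(i)>\theta$ if and only if $i$ is the $\prec$-least position of $I(i,f_i+\theta)$.
A finite depth is positive and equals $h_t-f_i$ for some step $t$ of $I(i,h_t)$.

\begin{lemma}\label{lem:stable}
If $d(i)>\theta$, then there is no $\theta$-move from $C_i$ and no strict $\theta$-move from $\ov{C_i}$.
\end{lemma}

\begin{proof}
Put $\eta=f_i+\theta$, and let $x$ and $y$ be the first and last positions of $I(i,\eta)$.

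Suppose that $\pi$ is a minimal $\theta$-move from $C_i$, with vertex set $H$.
Obtain $\sigma'$ from $\sigma$ by removing $H$ and inserting $\pi$ right after $C_i$.
The vertices of $H$ now have heights at most $\eta$.
No other vertex moves earlier or gains height, since $f(C\cup H)\leq f(C)$ for all $C\supseteq C_i$.
If $y<n$, then $v_{y+1}$ keeps its key by Observation~\ref{obs:best}(ii), so it is not in $H$ and no vertex of $H$ follows it in $\sigma$.
Hence $H\subseteq C_y$.
By Lemma~\ref{lem:linked}, some $j$ with $i<j\leq y$ has $f_j\leq f_i$. This contradicts $d(i)>\theta$.

Now suppose that there is a strict $\theta$-move from $\ov{C_i}$.
Restrict it to the smallest minimizer $H$ of $f(\cdot\mid\ov{C_i})$ among the subsets of its vertex set, using Lemma~\ref{lem:moves}(i).
Obtain $\sigma'$ by moving $H$ to the end of $C_i$, in the reverse order of this move.
The vertices of $H$ again have heights at most $\eta$.
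If $C\subseteq C_i$ meets $H$, then
\[f(C\setminus H)\leq f(C)+f(C_i\setminus H)-f(C_i\setminus(H\setminus C))<f(C).\]
So a vertex outside $H$ either keeps its key, or moves earlier and loses height.
If $x>0$, then $v_x$ keeps its key, so it is not in $H$ and no vertex of $H$ precedes it in $\sigma$.
Hence $C_x\subseteq C_i\setminus H$.
By Lemma~\ref{lem:linked}, some $j$ with $x\leq j<i$ has $f_j<f_i$, which is again a contradiction.
\end{proof}

\begin{lemma}\label{lem:distinct}
Distinct positions have distinct depths.
\end{lemma}

\begin{proof}
Suppose that $z\neq z'$ have the same depth $\theta$, which must be finite.
The fractional part of $\theta$ identifies a step $t$ with $f_z=f_{z'}=h_t-\theta$, and $I(z,h_t)=I(z',h_t)$ contains this step.
Removing step $t$ splits this interval into two, all of whose steps are lower than $h_t$.
Each of $z,z'$ is $\prec$-least in its own part. So they lie in different parts, and one of them is $\prec$-least in the whole interval.
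Its depth then exceeds $\theta$, a contradiction.
\end{proof}

\begin{definition}
For $x<y$, the sequence $\sigma(x,y]$ is a \emph{piece} if $d(i)<\min\{d(x),d(y)\}$ whenever $x<i<y$.
\end{definition}

The ordering $\sigma$ is itself a piece, because $d(0)=\max_t h_t$ and $d(i)\leq d(0)-f_i$ for $0<i<n$.
By Lemma~\ref{lem:distinct}, a piece with at least two vertices splits into two pieces at its deepest internal position.
We call the depth of that position the \emph{threshold} of the piece.
The following lemma links pieces to Theorem~\ref{thm:count}.

\begin{lemma}\label{lem:piece}
Let $\pi$ be a piece with vertex set $S$, where $|S|\geq2$, and with threshold $\theta$.
Take closures with respect to $\theta$ and any repertoire containing $\pi$, and put $U=\cl(S)$. Then:
\begin{enumerate}
\item[(P1)] $S$ is connected.
\item[(P2)] $U=\cl(\partial S_1\cup\{v\}\cup\partial S_2)$ for some $v\in S$, where $S_1$ and $S_2$ are the sets of vertices before and after $v$ in $\pi$.
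\item[(P3)] $S=U\setminus\cl(J)$ for some $J\subseteq N(U)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\pi=\sigma(x,y]$, and let $v=v_p$ be its highest vertex.

\begin{claim}\label{cl:drain}
If $p\leq i<y$, then $\sigma(i,y]$ is a $\theta$-move from $C_i$.
If $x<i<p$, then the reversal of $\sigma(x,i]$ is a strict $\theta$-move from $\ov{C_i}$.
\end{claim}
\begin{proof}
Let $p\leq i<y$ and $I=I(i,f_i+\theta)$.
If $y\notin I$, then $h_p>f_i+\theta$, so $I$ consists of internal positions of the piece.
The $\prec$-least of them has depth greater than $\theta$, contrary to the definition of $\theta$.
So $y\in I$. If $i\prec y$, then $d(y)\leq f_i+\theta-f_y\leq\theta$, which is false. Hence $y\prec i$, and the first assertion follows.
For $x<i<p$, the same argument gives $x\in I(i,f_i+\theta)$ and $x\prec i$. As $x<i$, this means that $f_x<f_i$.
\cqed\end{proof}

We prove (P1) by induction on $|S|$. Let $z$ be the deepest internal position, so that the pieces $\sigma(x,z]$ and $\sigma(z,y]$ are connected.
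Suppose that no edge joins them.
If $z\geq p$, then Claim~\ref{cl:drain} and locality make $\sigma(z,y]$ a $\theta$-move from $C_x$.
If $z<p$, they make the reversal of $\sigma(x,z]$ a strict $\theta$-move from $\ov{C_y}$.
Both contradict Lemma~\ref{lem:stable}.

For (P2), we show that $Q=\cl(\partial S_2)$ contains $S_2$.
Suppose that $p\leq i<y$ and $C_i\setminus C_p\subseteq Q$, as is the case for $i=p$. Let $j>i$ be least with $f_j\leq f_i$.
By Claim~\ref{cl:drain}, we have $j\leq y$, and $\sigma(i,j]$ is a $\theta$-move from $C_i$.
It is tight by Lemma~\ref{lem:linked}, applied to $[C_i,C_j]$ and $[C_i,C_{j-1}]$.
By Lemma~\ref{lem:moves}(iii), its vertices outside $Q$, if there are any, form a $\theta$-move from $C_i\cup Q$.
These vertices are not in $\partial S_2$, so they have no neighbor in $C_i\setminus Q\subseteq C_p$.
By locality, they would form a $\theta$-move from $Q$, which is closed.
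Hence $C_j\setminus C_p\subseteq Q$, and repeating the argument gives $S_2\subseteq Q$.
The same argument in the reverse direction gives $S_1\subseteq\cl(\partial S_1)$. This proves (P2).

For (P3), put $X=C_x$ and $J=X\cap N(U)$.
By Lemma~\ref{lem:stable}, the sets $X$ and $C_y$ are closed. Thus $\cl(J)\subseteq X$ is disjoint from $S$, and $U\setminus S\subseteq X$.
It remains to show that $U\setminus S\subseteq\cl(J)$, and we may assume that $U\neq S$.

Let $\tau_1,\ldots,\tau_m$ be minimal moves of the repertoire leading from $S$ to $U$, with vertex sets $H_1,\ldots,H_m$.
Put $X_t=X\setminus(H_1\cup\cdots\cup H_t)$.
By Lemma~\ref{lem:moves}(iii), each $\tau_t$ is a $\theta$-move from $\ov{X_{t-1}}$, so $\tau_1\circ\cdots\circ\tau_m$ is a $\theta$-move from $\ov X$.
There is no strict $\theta$-move from $\ov X$, so Lemma~\ref{lem:moves}(i) shows that $f\geq f(X)$ on $[X_m,X]$.
It follows that $f(X_t)=f(X)$ for all $t$, and that the reversal of $\tau_t$ is a tight $\theta$-move from $X_t$.
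By locality, it is also a tight $\theta$-move from $J\cup H_{t+1}\cup\cdots\cup H_m$.
Applying Lemma~\ref{lem:closure}(i) for $t=m,\ldots,1$ completes the proof.
\end{proof}

\section{A single-exponential algorithm}

Let $k\geq1$ be the target width. Call a sequence \emph{narrow} if the vertex set $Z$ of each of its intervals has $f(Z)\leq2k$.
An ordering of width at most $k$ is narrow, since $f(Y\setminus X)\leq f(X)+f(Y)$.
If some vertex has $f(\{v\})>2k$, we reject at once. So we may assume that there are at most $kn$ hyperedges.
The repertoire \emph{generated} by a list of sequences consists of their subsequences and the reversals of those.

\begin{lemma}\label{lem:compute}
Given a nonempty list $\mathcal C$ of narrow sequences, a number $\theta$, and a set $A$, the closure of $A$ for $\theta$ and the repertoire generated by $\mathcal C$ can be computed in time $|\mathcal C|\cdot2^{O(\rho k)}\cdot n^{O(1)}$.
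\end{lemma}

\begin{proof}
By Lemma~\ref{lem:closure}(ii), it suffices to solve the following task $O(n|\mathcal C|)$ times: given a set $A$ and a narrow sequence $\pi$, find a shortest subsequence of $\pi$ that is a $\theta$-move from $A$, if one exists.

Scan $\pi$, and either take or skip each vertex outside $A$.
If $Z$ has been taken from the current prefix $P$, record only $Z\cap\partial P$, $|Z|$, and $f(Z\mid A)$.
As $|\partial P|\leq2\rho k$, there are $2^{O(\rho k)}\cdot n^{O(1)}$ states.
By locality, the state determines $f(\{v\}\mid A\cup Z)$ for the next vertex $v\notin A$. So it determines the height of $v$ and both possible next states.
We allow taking $v$ only if its height is at most $\theta$, and we look for a reachable final state with $f(Z\mid A)\leq0$ and the least positive $|Z|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\Theta=\{a+\eps(v)\colon a\in\{0,\ldots,k\},\ v\in V\}$.
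The algorithm maintains a list $\mathcal L$, which initially consists of all one-vertex sequences. It performs the following round $n$ times.
\begin{enumerate}
\item Let $\mathcal C$ consist of all narrow sequences $\pi_1\circ\pi_2$, where $\pi_1,\pi_2\in\mathcal L$ are disjoint. Let $\M$ be the repertoire generated by $\mathcal C$.
\item Call a set $S$ \emph{admissible} if it is the vertex set of some $\pi\in\mathcal C$ for which (P1)--(P3) hold, with closures taken for $\M$ and some $\theta\in\Theta$.
\item Reset $\mathcal L$ to the one-vertex sequences. For each admissible $S$ and each $I\subseteq N(S)$, add to $\mathcal L$ the member of $\mathcal C$ with vertex set $S$ that is best over $I$.
\end{enumerate}
At the end, the algorithm outputs an ordering of $V$ of width at most $k$ if $\mathcal L$ contains one, and rejects otherwise.

Suppose that the cutwidth is at most $k$. Then all pieces of $\sigma$ are narrow, and their thresholds lie in $\Theta$.
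We show by induction that after $t$ rounds, $\mathcal L$ contains every piece $\pi$ with at most $t+1$ vertices. One-vertex pieces are always present.
Any other such piece is the concatenation of two shorter ones, so it belongs to $\mathcal C$ in round $t$.
Its vertex set is admissible by Lemma~\ref{lem:piece}, and Step~3 retains $\pi$ by Observation~\ref{obs:best}(i).
Thus the final list contains $\sigma$, and the algorithm is correct.

To bound the running time, consider any round, on any input, and fix $\theta\in\Theta$.
If $S$ is admissible through $\theta$, then $U=\cl(S)$ is connected and $\delta(U)\leq\rho f(S)\leq2\rho k$.
By (P2) and narrowness, $U$ is the closure of a nonempty set of at most $4\rho k+1$ vertices.
Theorem~\ref{thm:count} leaves $2^{O(\rho^2k)}\cdot n$ possibilities for $U$.
By (P3), each of them accounts for at most $2^{2\rho k}$ sets $S$, and each $S$ contributes at most $2^{2\rho k}$ sequences in Step~3.
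Since $|\Theta|=(k+1)n$, after every round we have
\[|\mathcal L|\leq2^{O(\rho^2k)}\cdot n^2.\]
The next list $\mathcal C$ has at most $|\mathcal L|^2$ members.
Admissibility is tested by trying all choices of $\pi$, $\theta$, $v$, and $J$, and applying Lemma~\ref{lem:compute}.
The total time is $2^{O(\rho^2k)}\cdot n^{O(1)}$, and $\rho^2=O(r^4)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
We apply Theorem~\ref{thm:main} for $k=1,2,\ldots$ until it succeeds.
The cutwidth is at most $\Delta(p+1)$, and $p=O(w\log n)$~\cite{KS}. This gives the first statement.

For the second, discard isolated vertices. Form a hypergraph whose vertices are two copies of each edge of the graph.
For each vertex $u$ of the graph, add the hyperedge consisting of all copies of edges incident with $u$. It has size at most $2\Delta$.
We claim that this hypergraph has cutwidth $p+1$.

Given a path decomposition, assign each edge to a bag containing its ends, and order the copies by their bags.
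If a prefix cuts the hyperedge of $u$, then $u$ lies in the bag of the last element of that prefix. So the cutwidth is at most $p+1$.
Conversely, given an ordering, form for each prefix the bag of those vertices whose hyperedges it cuts.
The bags containing a given vertex are consecutive, and both ends of an edge lie in the bag of any prefix that separates its two copies.
So the bags form a path decomposition, and the ordering has width at least $p+1$.
\end{proof}

\section{Conclusions}

We have shown that cutwidth can be computed exactly in single-exponential fixed-parameter time.
The algorithm only concatenates sequences and tests them against one another, and randomness appears only in the proof that few sequences survive.
The base of the exponent given by our analysis is enormous. A direct proof of Theorem~\ref{thm:count} might give a reasonable one.

Two questions remain. The first is whether cutwidth can be computed in time $2^{O(k)}\cdot n$, which would combine Theorem~\ref{thm:main} with the linear dependence on $n$ achieved in~\cite{TSB1,GPRTW}.
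The second is whether the degree can be removed from the bound for pathwidth.
Our proof needs small cuts of the hypergraph to be small cuts of $G$, and this fails when hyperedges are large.

\end{document}
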